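\documentclass[pra,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title{Device-Independent Extraction from Any Source of Linear Min-Entropy\\ with a Constant Number of Devices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $t\ge2$ untrusted, separated devices can amplify a single public $n$-bit source of any constant min-entropy rate above $1/t$, with no block structure. The protocol runs in polynomial time, tolerates constant noise, and outputs $\Omega(n)$ bits with error $2^{-\Omega(n)}$ against quantum adversaries in the Markov model. We also prove that the rate $1/t$ is the exact threshold for protocols with $o(n)$ rounds, and that non-adaptive protocols of any length need $\Omega(n/k)$ devices for min-entropy $k$.
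\end{abstract}

\maketitle

\section{Introduction}

An $(n,k)$ source is an $n$-bit string that an adversary can guess with probability at most $2^{-k}$. No deterministic classical procedure turns every such source into a uniform bit. This remains so for Santha-Vazirani (SV) sources, in which each bit is somewhat unpredictable given the earlier ones \cite{SV}. Bell tests on untrusted quantum devices get around this obstacle \cite{CR}. The scarce resource is then the number of devices that have to be shielded from each other. Two suffice for SV sources, whereas the known protocols for general sources of low rate use a number that grows with $n$.

In this paper we show that $t$ devices suffice whenever $k/n$ is a constant above $1/t$ (Theorem~\ref{thm:main}). Thus two devices handle every rate above $1/2$, and every positive rate is handled by a number of devices that depends on neither $n$ nor the error. The output has linear length and is exponentially close to uniform, even if the source is published afterwards. We complement this with classical attacks (Theorem~\ref{thm:lower}). They show that $1/t$ cannot be lowered with $o(n)$ rounds, and that a non-adaptive protocol with a constant number of devices needs linear min-entropy.

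\section{Background}

Amplification of SV sources was introduced by Colbeck and Renner \cite{CR} and extended to arbitrary bias in \cite{Gal,Bra}. Kessler and Arnon-Friedman \cite{KAF} achieved it with two devices for public sources and quantum adversaries. They assume that the source and the devices are independent given the adversary's information, and we work in this Markov model.

For general min-entropy sources, Chung, Shi and Wu \cite{CSW} gave a protocol that needs no Markov assumption. It uses a number of devices polynomial in $n$ and in the inverse error. The protocol of Bouda et al.\ \cite{BPPP} also uses polynomially many. Plesch and Pivoluska \cite{PP} obtained one bit from three noiseless devices at rates above $\frac14\log 10\approx0.83$, with a restricted analysis of quantum attacks. On the negative side, Thinh, Sheridan and Scarani \cite{TSS} bounded the min-entropy needed in the inputs of a repeated Bell test.

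The closest work is that of Ramanathan \cite{Ram}. It proposes a two-device protocol for two $n$-bit blocks of conditional min-entropies $k_1=n^\alpha$ and $k_2\ge(1/2+\delta')n$, with $O(\log n)$ output bits and inverse-polynomial error. Our case $t=2$ needs the second block only, and improves both the length and the error exponentially. We use no result of \cite{Ram}; Remark~\ref{rem:attack} gives an attack on that protocol by devices with memory.

Several of our tools are borrowed. The games are Arkhipov's graph versions \cite{Ark} of the Mermin-Peres magic square \cite{MP}, analysed by the usual rigidity argument \cite{WBMS}. Sorting rounds by the conditional distribution of their inputs appears in \cite{PP}. Randomness that is hidden from the other devices was studied in \cite{MS17,MFSR}, and the reduction to exactly anticommuting operators is in the spirit of \cite{MS16}. The extraction step combines the pretty good measurement, as in \cite{KT}, with the disjointness argument of Babai, Frankl and Simon \cite{BFS} and the extractor of Li \cite{Li}. The attacks draw on sunflowers \cite{ER} and on Vorob'ev's gluing of marginals \cite{Vor}.

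\section{Min-Entropy Sources}

Logarithms are binary, $h_2$ is the binary entropy, and $[M]=\{1,\dots,M\}$.

\begin{definition}
For classical $X$ and quantum $E$, $H_{\min}(X|E)$ is minus the logarithm of the largest probability of guessing $X$ by measuring $E$. For an $n$-bit $X$, the rate is $H_{\min}(X|E)/n$.
\end{definition}

\begin{definition}
A function $\Ext$ of two strings is a $(k_0,\epsilon_0)$ two-source extractor if its output is within statistical distance $\epsilon_0$ of uniform whenever its inputs are independent and each has min-entropy at least $k_0$.
\end{definition}

\section{Setting}

Fix $t\ge2$ and $\delta>0$. A deterministic user holds $X\in\{0,1\}^n$ and exchanges classical messages with devices $D=(D_1,\dots,D_t)$. The user then aborts or outputs $R\in\{0,1\}^m$. The adversary holds a system $E$, which includes any classical side information.

\subsection{Assumptions}

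\begin{enumerate}
\item The devices and the adversary are quantum systems of arbitrary finite dimension. They may be entangled, and the devices may have memory.
\item A device communicates with the user only, and answers each question before receiving the next.
\item $H_{\min}(X|E)\ge(1/t+2\delta)n$.
\item The initial state satisfies $I(X:D|E)=0$.
\end{enumerate}

Assumption 4 is Eq.~(1) of \cite{KAF}, and it implies the round-by-round Markov conditions of \cite{Ram}. It holds, for example, when $X$ is correlated with the devices and the adversary only through a classical variable known to the adversary.

\begin{definition}
Let $\sigma_{RXE}$ be the subnormalised final state on the event of not aborting, and let $U_m$ be the fully mixed state of $m$ bits. A protocol is $\epsilon$-secret if $\|\sigma_{RXE}-U_m\otimes\sigma_{XE}\|_1\le\epsilon$ whenever the assumptions hold.
\end{definition}

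\begin{lemma}\label{lem:product}
At the cost of adding $2^{1-\delta n}$ to $\epsilon$, we may assume that $X$ is independent of $DE$, with a distribution $P$ obeying
\begin{equation}\label{eq:P}
\max_xP(x)\le2^{-n/t-\delta n}.
\end{equation}
\end{lemma}
\begin{proof}
By \cite{HJPW}, Assumption 4 gives a decomposition $E=\bigoplus_\lambda E_1^\lambda\otimes E_2^\lambda$ in which the state is $\bigoplus_\lambda p_\lambda\,\rho^\lambda_{XE_1}\otimes\rho^\lambda_{E_2D}$. Since $\lambda$ can be read from $E$, we have $\sum_\lambda p_\lambda\max_xP_\lambda(x)\le2^{-n/t-2\delta n}$. So $P_\lambda$ obeys \eqref{eq:P} except with probability $2^{-\delta n}$. Given $\lambda$, the system $E_1$ can be prepared from $X$ after the protocol, which does not increase the distance.
\end{proof}

We make this assumption in the security proof. After giving a purification to $E$ and adding ancillas to the devices, the state of $DE$ is pure. In each round a device then makes a projective measurement, determined by its question and by its own earlier questions and answers.

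\section{The Protocol}

\textbf{Parameters.} Let $C=(728t)^t$, fix an integer $b\ge4\log(4C)/(t\delta)$, and put $M=2^b$. There are $N=n/(tb)$ rounds. We take $N$ to be an integer; otherwise give the $O(1)$ surplus bits to $E$ and use a slightly smaller $\delta$. The noise threshold $\eta$, the output length $m$ and the extractor $\Ext$ are fixed below.

\begin{definition}
For $p<q$, consider the complete bipartite graph between the $M$ possible questions to $D_p$ and the $M$ possible questions to $D_q$. A \emph{square} $H$ is a labelled subgraph consisting of three row vertices, three column vertices and nine internally disjoint paths, where path $ij$ joins row $i$ to column $j$. We require that path $11$ is a single edge and that row $1$ is a question to $D_p$. We call $p$ the \emph{owner} of $H$.
\end{definition}

Each square defines a game. A device that is asked a vertex of $H$ assigns signs to the edges of $H$ at that vertex, with product $-1$ at column $3$ and $+1$ at every other vertex. It does so by returning two bits: these give all signs but one, the product rule defines the last, and unused bits are ignored. The game \emph{fails} if the two questions form an edge of $H$ and the two signs for that edge differ. The number $\Lambda$ of squares, over all pairs of devices, is a constant.

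\begin{center}\hrulefill\\ \textbf{Protocol}\end{center}
\begin{enumerate}
\item Read the source as $x=(x_1,\dots,x_N)$ with $x_i\in[M]^t$.
\item In round $i$, send the $p$-th coordinate of $x_i$ to $D_p$, for each $p$. Each device answers the games of all squares that involve it. The round is \emph{lost} if any game fails.
\item Abort if more than $\eta N$ rounds are lost.
\item Let $a^p$ be the string of all answers of $D_p$. Output the first $m$ bits of $\bigoplus_{p=1}^t\Ext(a^p,x)$.
\end{enumerate}
\noindent\hrulefill

\medskip
The whole source is used both for the test and for extraction. We will show that the test certifies entropy early, at a time when the rest of the source is still unpredictable to the device that produced this entropy.

\section{Good Rounds of the Source}

Put $\pi=M^{-2t}$. Given $x_{<i}$, let $\mathcal T=\{u\in[M]^t:P(u|x_{<i})\ge\pi\}$, and call round $i$ \emph{good} if $|\mathcal T|>CM$.

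\begin{lemma}\label{lem:square}
In a good round there is a square each of whose edges is asked with conditional probability at least $\pi$.
\end{lemma}
\begin{proof}
Let $G_{pq}$ be the bipartite graph obtained by projecting $\mathcal T$ to coordinates $p,q$. Suppose that no $G_{pq}$ has a subgraph of average degree at least $728$. Repeatedly removing a vertex of least degree orients each $G_{pq}$ with out-degrees below $728$. Every tuple in $\mathcal T$ then spans a tournament, which has a directed Hamiltonian path. Counting these paths gives $|\mathcal T|\le t!\,M\,728^{t-1}\le CM$, a contradiction.

A graph of average degree at least $4j$ has a $j$-connected subgraph \cite{Mad}, so some $G_{pq}$ has a $182$-connected subgraph. In it choose an edge as path $11$, and four further vertices as the other rows and columns. For the sixteen ends of the eight missing paths, choose distinct neighbours outside these six vertices. Deleting the six vertices leaves a $176$-connected graph. In a $22j$-connected graph, any $j$ disjoint pairs of vertices can be joined by disjoint paths \cite{BT}. Taking $j=8$ completes the square.
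\end{proof}

For each good round we fix such a square as a function of $x_{<i}$, and say that its owner owns the round. Let $g=\lfloor\delta N/4\rfloor$. Let $\tau$ be the index of the $g$-th good round, or $N$ if there is none. Call the prefix $h=x_{\le\tau}$ \emph{typical} if
\begin{equation}\label{eq:typ}
P(h)\ge2^{-b\tau-3\delta n/4}.
\end{equation}

\begin{proposition}\label{prop:typ}
The prefix is typical except with probability $2^{-\delta n/8}$. Every typical prefix contains $g$ good rounds.
\end{proposition}
\begin{proof}
The sum $\sum_uP(u|x_{<i})^{1/2}$ is always at most $M^{t/2}$. In a round that is not good, it is at most $\sqrt{CM}+M^t\sqrt\pi\le\sqrt{4CM}$. Hence, if $g_j$ counts the good rounds up to $j$,
\[
V_j=P(x_{\le j})^{-1/2}(4CM)^{-j/2}M^{-tg_j/2}
\]
is a supermartingale with $V_0=1$. Except with probability $2^{-\delta n/8}$ we have $V_\tau\le2^{\delta n/8}$, and then
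\[
-\log P(h)\le b\tau+N\log(4C)+tbg+\delta n/4\le b\tau+3\delta n/4.
\]
Since $bN=n/t$, Eqs.~\eqref{eq:P} and \eqref{eq:typ} together exclude $\tau=N$.
\end{proof}

For each typical $h$ we fix a device $p(h)$ that owns at least $g/t$ of its rounds.

\section{Using the Good Rounds in a Bell Test}

Stop the protocol after a typical prefix $h$. Let $F$ consist of $E$, the quantum systems of all devices other than $p(h)$, and their answers so far. Let $\Gamma_h$ be the maximum, over measurements on $F$, of the probability that at most $\eta N$ rounds have been lost and the measurement guesses all answers of device $p(h)$.

\begin{proposition}\label{prop:guess}
There are constants $\eta_0>0$ and $0<\gamma\le\delta/4$ such that, for all $\eta\le\eta_0$ and large $n$,
\[
\sum_{h\ \mathrm{typical}}P(h)\,\Gamma_h\le2^{-\gamma n}.
\]
\end{proposition}

The proof is in Section~\ref{sec:acc}. It matters that $F$ contains the other devices, since their later answers enter both the output and the decision to abort.

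\section{Extraction}

Pad $a^p$ and $x$ to a common length $O(n)$. Let $\Ext$ be the extractor of Theorem~\ref{thm:Li} with $k_0=\lfloor\gamma n/4\rfloor$. For a nonzero $z\in\{0,1\}^m$, where $m\le k_0$, write $\chi(a,x)=(-1)^{z\cdot\Ext(a,x)}$, using the first $m$ output bits.

The decision to abort depends on both inputs of $\Ext$, so it could bias the output. The next lemma rules this out. For a nonnegative measure $\mu$, let $|\mu|$ be its total mass and $\|\mu\|_\infty$ its largest value.

\begin{lemma}\label{lem:rect}
There is a constant $0<\gamma'\le\gamma/2$, independent of $\eta$ and $m$, such that the following holds for large $n$. Let $\mu,\nu$ be nonnegative measures, let $f(x)\in\{\pm1\}$, and let $\Delta(a,x)=\prod_{i=1}^N\Delta_i(a,x_i)$ with $\Delta_i\in\{0,1\}$. Then
\[
\Big|\sum_{a,x}\mu(a)\nu(x)\chi(a,x)f(x)\Delta(a,x)\Big|
\le2^{-\gamma'n}|\mu||\nu|+2^{\gamma n/2}\big(\|\mu\|_\infty|\nu|+|\mu|\,\|\nu\|_\infty\big).
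\]
\end{lemma}

The proof is in Section~\ref{sec:ext}. Record which games fail in a vector of $\mathbb F_2^{\Lambda N}$. The protocol accepts when this vector lies in the set $\mathcal B$ of vectors supported on at most $\eta N$ rounds. For $\eta\le1/2$,
\begin{equation}\label{eq:B}
|\mathcal B|\le2^{(h_2(\eta)+\eta\Lambda)N}.
\end{equation}
Let $\rho_E^{x,\mathbf a}$ be the subnormalised state of $E$ when the devices give answers $\mathbf a$ to questions $x$, and put
\[
\beta_z(x)=\Big\|\sum_{\mathbf a\ \mathrm{accepted}}(-1)^{z\cdot R(x,\mathbf a)}\rho_E^{x,\mathbf a}\Big\|_1\le1.
\]

\begin{proposition}\label{prop:bias}
For $\eta\le\eta_0$, $z\ne0$ and large $n$, we have $\sum_xP(x)\beta_z(x)\le2^{-\delta n/8}+2|\mathcal B|\,2^{-\gamma'n/2}$.
\end{proposition}
\begin{proof}
Fix a typical $h$, put $p=p(h)$, and fix the questions $y$ that $D_p$ receives after round $\tau$. Let $\nu=\nu_{h,y}$ be the unnormalised restriction of $P$ to the strings consistent with $h$ and $y$. There are $2^{b(N-\tau)}$ values of $y$, so \eqref{eq:P} and \eqref{eq:typ} give
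\begin{equation}\label{eq:seed}
\sum_{h\ \mathrm{typical}}\sum_y\|\nu_{h,y}\|_\infty\le\sum_{h\ \mathrm{typical}}2^{-b\tau-\delta n}\le2^{-\delta n/4}\le2^{-\gamma n}.
\end{equation}

Operations of different devices commute. We may therefore run $D_p$ to the end while the others wait at round $\tau$. Let $\rho_a$ be the subnormalised state of $F$ on the event that the complete answer string of $D_p$ is $a$ and at most $\eta N$ of the first $\tau$ rounds are lost. It depends on $x$ only through $h$ and $y$. Put $\rho=\sum_a\rho_a$ and, with inverses taken on the support,
\[
Q(a,a')=\Tr\big(\rho_a\,\rho^{-1/2}\rho_{a'}\rho^{-1/2}\big)\ge0.
\]
This is the probability of the answer $a$ together with the outcome $a'$ of the pretty good measurement on $F$. Guessing the likeliest $a$ from $a'$ is a valid strategy, so
\begin{equation}\label{eq:Q}
\sum_{a,a'}Q(a,a')\le1,\qquad\sum_{a'}\max_aQ(a,a')\le\Gamma_h.
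\end{equation}

Running the other devices to the end is an instrument $\{\Phi^x_{\bar a}\}$ from $F$ to $E$, where $\bar a$ lists all their answers. For accepted answers, $\rho_E^{x,a,\bar a}=\Phi^x_{\bar a}(\rho_a)$. The vector of failures has the form $L_xa+c_x(\bar a)$, where $L_x$ is linear over $\mathbb F_2$ and its rows for round $i$ depend only on $x_i$. Expand
\[
\mathbf1[u\in\mathcal B]=\sum_{u'\in\mathcal B}\EE_s(-1)^{s\cdot(u+u')},
\]
with $s$ uniform in $\mathbb F_2^{\Lambda N}$. The operator defining $\beta_z(x)$ becomes $\sum_{u'}\EE_s\sum_{\bar a}\pm\Phi^x_{\bar a}(Y_s)$, where
\[
Y_s=\sum_a\chi(a,x)(-1)^{s\cdot L_xa}\rho_a.
\]
An instrument satisfies $\sum_{\bar a}\|\Phi^x_{\bar a}(Y_s)\|_1\le\|Y_s\|_1$. H\"older's inequality and $\Tr\rho\le1$ give $\|Y_s\|_1\le\|\rho^{-1/4}Y_s\rho^{-1/4}\|_2$. Hence
\[
\beta_z(x)^2\le|\mathcal B|^2\,\EE_s\|\rho^{-1/4}Y_s\rho^{-1/4}\|_2^2
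=|\mathcal B|^2\sum_{a,a'}Q(a,a')\chi(a,x)\chi(a',x)\,\mathbf1[L_xa=L_xa'].
\]
For each $a'$, the indicator is a product over rounds. Apply Lemma~\ref{lem:rect} with $\mu=Q(\cdot,a')$ and $f=\chi(a',\cdot)$, and sum over $a'$ using \eqref{eq:Q}:
\[
\sum_x\nu(x)\beta_z(x)^2\le|\mathcal B|^2\Big[2^{-\gamma'n}|\nu|+2^{\gamma n/2}\big(\Gamma_h|\nu|+\|\nu\|_\infty\big)\Big].
\]
By Proposition~\ref{prop:guess} and \eqref{eq:seed}, the sum over $y$ and typical $h$ is at most $3|\mathcal B|^22^{-\gamma'n}$. The Cauchy-Schwarz inequality and Proposition~\ref{prop:typ} finish the proof.
\end{proof}

\section{Security}

\begin{theorem}\label{thm:main}
Let $t\ge2$, $\delta>0$ and $b\ge4\log(4C)/(t\delta)$ be constants. There are $\eta,c>0$ such that, for large $n$, the protocol with $m=\lfloor cn\rfloor$ runs in polynomial time and has the following properties.
\begin{enumerate}
\item[(i)] It is $2^{-cn}$-secret under Assumptions 1--4.
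\item[(ii)] There are honest devices, using $O(1)$ EPR pairs per round, that never lose a round. Devices that lose each round with probability at most $\eta/2$, given the past, cause an abort with probability at most $e^{-\eta^2N/2}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $c=\gamma'/8$. By \eqref{eq:B} we can choose $0<\eta\le\eta_0$ with $|\mathcal B|\le2^{cn}$. Fourier inversion in $R$, the triangle inequality and Proposition~\ref{prop:bias} give
\[
\|\sigma_{RXE}-U_m\otimes\sigma_{XE}\|_1\le\sum_{z\ne0}\sum_xP(x)\beta_z(x)
\le2^{cn}\big(2^{-\delta n/8}+2\cdot2^{-3cn}\big)\le3\cdot2^{-2cn},
\]
where we used $c\le\delta/64$. Adding the term from Lemma~\ref{lem:product} proves (i). The user performs $O(n)$ checks and $t$ evaluations of $\Ext$, so the time is polynomial.

For (ii), the Mermin-Peres square \cite{MP} consists of nine two-qubit observables. They commute within each row and column, with product $-1$ in column $3$ and $+1$ in the other rows and columns. For each square and round, let $D_p$ and $D_q$ share two EPR pairs. To obtain the sign of an edge on path $ij$, $D_p$ measures the observable in position $ij$, and $D_q$ measures its transpose. The product rules hold and the signs always agree. The statement about noise is the Azuma-Hoeffding inequality.
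\end{proof}

\section{Discussion}

Theorem~\ref{thm:main} is asymptotic. The alphabet has size $M=t^{O(1/\delta)}$ for the least allowed $b$, and all squares are played in every round, so the constants are far from practical. We do not know whether Assumption 4 can be removed.

\subsection{Sources of lower min-entropy}

Consider any deterministic protocol with $t$ devices and finite message sets. Call it \emph{complete} if some quantum devices make it accept with probability at least $1/2$ on a uniform source independent of them. Call it \emph{non-adaptive} if the questions depend on $x$ only, as in our protocol. Say that it is \emph{broken at $k$} if, for some deterministic classical devices and some source of min-entropy at least $k$, it always accepts and its first output bit is constant. Such an attack needs no side information, so it applies with or without Assumption 4.

\begin{theorem}\label{thm:lower}
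Let a complete protocol use $t$ devices and an $n$-bit source.
\begin{enumerate}
\item[(i)] If it asks each device at most $r$ questions, of any length and chosen adaptively, it is broken at $n/t-rt\log(12t)-2$.
\item[(ii)] If it is non-adaptive, with any number of rounds, it is broken at $n/(3t+1)-5$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:attack}. Theorem~\ref{thm:main} holds for every large constant $b$. Letting $b$ grow slowly enough gives a protocol with $o(n)$ rounds and vanishing error at any rate above $1/t$. By (i), this is the exact threshold for $o(n)$ rounds. By (ii), the least number of devices in a non-adaptive protocol for constant rate $k/n$ lies between $(n/k-1)/3$ and $\lfloor n/k\rfloor+1$. We leave open the exact constant for unboundedly many rounds, and whether (ii) extends to adaptive protocols.

\begin{remark}\label{rem:attack}
\normalfont In Protocol I of \cite{Ram}, the questions depend only on the first block $X_1$, and the test does not involve $X_2$. If that protocol is complete, the proof of (ii) gives deterministic devices that are accepted on at least $2^{n/7-4}$ values of $X_1$. For each of these, take $X_2$ uniform on the strings that give the more frequent first output bit. Keep at least half of the values of $X_1$, so that this bit is the same for all. The resulting block source has $k_1\ge n/7-5$ and $k_2\ge n-1$. The Markov conditions hold because the answers are functions of the questions, yet the first output bit is constant. So the guarantee stated there for $k_1=n^\alpha$ with $\alpha<1$ cannot hold for devices with memory.
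\end{remark}

\section{Supplemental Material}

\subsection{Randomness Extractors}\label{sec:ext}

\begin{theorem}[special case of Theorem 1.4 in \cite{Li}]\label{thm:Li}
For every $0<\alpha\le1$ there is $c_0>0$ such that, for large $n'$ and integer $\alpha n'\le k_0\le n'$, there is a polynomial-time $(k_0,2^{-c_0n'})$ two-source extractor $\{0,1\}^{n'}\times\{0,1\}^{n'}\to\{0,1\}^{k_0}$.
\end{theorem}

A random function also has these parameters \cite{CG}, so only our running time relies on \cite{Li}.

\begin{proof}[Proof of Lemma~\ref{lem:rect}]
Let $\epsilon_0=2^{-\Omega(n)}$ be the error of $\Ext$. All nonnegative measures obey
\begin{equation}\label{eq:one}
\Big|\sum_{a,x}\mu(a)\nu(x)\chi(a,x)\Big|\le2\epsilon_0|\mu||\nu|+2^{k_0}\big(\|\mu\|_\infty|\nu|+|\mu|\,\|\nu\|_\infty\big).
\end{equation}
Indeed, either both normalised measures have min-entropy at least $k_0$, or the last term is at least $|\mu||\nu|$.

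We now approximate $\Delta$ by few rectangles, following the idea of \cite{BFS}. By scaling, let $|\mu|=|\nu|=1$. Let $\mathcal U=[N]\times[M]^t$, so that $|\mathcal U|=O(n)$. Identify $x$ with the set $\{(i,x_i)\}_i$, and put $\mathcal F(a)=\{(i,u):\Delta_i(a,u)=0\}$. Then $\Delta(a,x)=1$ exactly when $x\cap\mathcal F(a)=\emptyset$. Choose a constant $0<\theta<1/2$ with $h_2(\theta)|\mathcal U|\le\gamma n/10$, and let $K=\lfloor2^{\theta\gamma n/10}\rfloor$.

Draw $a_1,\dots,a_K$ independently from $\mu$. For a given $x$, start with $W=\emptyset$ and scan the samples in order. Select $a_j$ if $\Delta(a_j,x)=1$ and $|\mathcal F(a_j)\setminus W|>\theta|\mathcal U|$, and in that case add $\mathcal F(a_j)$ to $W$. At most $1/\theta$ samples are selected. Since $W$ only grows, the probability of selecting $a_j$ is non-increasing in $j$. So $a_K$ is selected with probability at most $1/(\theta K)$.

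Fix $a_1,\dots,a_{K-1}$ so that this bound holds on average over $x\sim\nu$, and let $W(x)$ be the set built from them. It is disjoint from $x$ and takes at most $K^{1/\theta}\le2^{\gamma n/10}$ values. Apart from a set of $(\mu\times\nu)$-measure at most $1/(\theta K)$, the set $\{\Delta=1\}$ is the disjoint union of the rectangles
\[
\{a:\mathcal F(a)\setminus W=V\}\times\{x:W(x)=W,\ x\cap V=\emptyset,\ f(x)=\varsigma\},
\]
over the possible $W$, the sets $V$ with $|V|\le\theta|\mathcal U|$, and $\varsigma=\pm1$. There are at most $2\cdot2^{\gamma n/5}\le2^{\gamma n/4}$ of them. Apply \eqref{eq:one} on each and sum. This gives the claim for any $\gamma'\le\gamma/2$ with $2\epsilon_0+1/(\theta K)\le2^{-\gamma'n}$, which holds for a small constant $\gamma'>0$ and large $n$.
\end{proof}

\subsection{Entropy Accumulation}\label{sec:acc}

Consider one round, a unit vector $\psi$, and a square $H$ between its owner $D_p$ and $D_q$. For an edge $e$, let $A_e$ and $B_e$ be the $\pm1$-valued observables by which $D_p$ and $D_q$ assign a sign to $e$ when asked their endpoints of $e$. Let
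\[
\zeta=\max_e\tfrac14\|(A_e-B_e)\psi\|^2
\]
be the largest failure probability on an edge. Let $e_*$ be the edge of path $12$ at row $1$, and $f_*$ the edge of path $21$ at column $1$. When the edge $11$ is asked, $D_p$ measures $Z=A_{e_*}$ and $D_q$ measures $B_{f_*}$. Define
\[
T=\tfrac12(A_{f_*}-ZA_{f_*}Z),\qquad S_\pm=\tfrac12(1\pm T).
\]
These operators act on $D_p$ and do not depend on $\psi$.

\begin{lemma}\label{lem:rigid}
There is a constant $\kappa\ge1$, depending only on $M$, such that for $o=\pm1$,
\[
\sum_{s=\pm1}S_s\frac{1+oZ}2S_s\le\frac12,\qquad\qquad
\sum_{s=\pm1}\Big\|\frac{1-sB_{f_*}}2S_s\psi\Big\|^2\le\kappa\zeta.
\]
\end{lemma}
\begin{proof}
$T$ is a Hermitian contraction that anticommutes with $Z$. With $\Pi_o=(1+oZ)/2$, the first sum equals $\frac12(\Pi_o+\Pi_{-o}T^2\Pi_{-o})\le\frac12$. The second sum equals $\frac14\|(B_{f_*}-T)\psi\|^2$, and
\[
\|(B_{f_*}-T)\psi\|\le2\sqrt\zeta+\tfrac12\|(ZA_{f_*}+A_{f_*}Z)\psi\|.
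\]

It remains to bound the anticommutator. Moving one factor at a time gives $\|(A_{e_1}\cdots A_{e_j}-B_{e_j}\cdots B_{e_1})\psi\|\le2j\sqrt\zeta$. The commutation and product rules at a vertex hold exactly either for the $A$'s or for the $B$'s. So applying any such rule inside a product of at most five $A$'s changes its action on $\psi$ by $O(\sqrt\zeta)$. In particular, one edge of a path can be replaced by another at cost $O(M\sqrt\zeta)$.

Let $O_{ij}$ be $A_e$ for a fixed edge $e$ of path $ij$, with $O_{12}=Z$ and $O_{21}=A_{f_*}$. Up to errors $O(M\sqrt\zeta)$, and using $O_{22}^2=1$,
\begin{align*}
O_{33}O_{22}\psi&\approx O_{31}O_{32}O_{22}\psi\approx O_{11}O_{21}O_{12}\psi,\\
O_{33}O_{22}\psi&\approx-O_{13}O_{23}O_{22}\psi\approx-O_{11}O_{12}O_{21}\psi.
\end{align*}
As $O_{11}$ is unitary, the lemma holds with $\kappa=O(M^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:guess}]
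Fix $p$. For each typical $h$ with $p(h)=p$, fix an optimal guessing measurement $\{G^{\bar a}_a\}_a$, and use an arbitrary one for other $h$. Here $a$ and $\bar a$ are the answers of $D_p$ and of the other devices up to round $\tau$. Let $\ell$ be the number of lost rounds up to $\tau$. Let $\mathcal A$ be the event that $h$ is typical, $p(h)=p$ and $\ell\le\eta N$, and let $\mathcal G$ be the event of a correct guess. We must bound $\Pr[\mathcal A\cap\mathcal G]$.

\emph{A virtual experiment.} Put $\xi=\pi/(72\kappa)$. In a good round owned by $p$, if the edge $11$ of its square is asked, \emph{mark} the round using a fresh coin. Choose the bias so that a mark has probability exactly $\xi$ given $x_{<i}$. By Lemma~\ref{lem:square}, every edge of the square is still asked without a mark with probability at least $\pi/2$. Let $J$ be the number of marks up to $\tau$.

In the virtual experiment, $D_p$ begins each marked round $i$ with the measurement whose Kraus operators are $S_\pm$, and obtains a sign $s_i$. Since $S_+^2+S_-^2\le1$, this defines a subprobability measure. We write $\mathbb V$ for its expectation. Let $\omega_i=6/5$ if $s_i$ equals the sign that $D_q$ gives to $f_*$ in that round, and $\omega_i=6$ otherwise. Let $\omega$ be the product of the $\omega_i$ over marked rounds.

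Fix $h$, the marks and all answers. Because $S_++S_-=1$, the real unnormalised final vector is the sum $\sum_{\mathbf s}\psi_{\mathbf s}$ of the virtual ones. Also $\sum_{\mathbf s}1/\omega=(5/6+1/6)^J=1$. For $G=G_a^{\bar a}$, Cauchy-Schwarz gives $\|\sqrt G\sum_{\mathbf s}\psi_{\mathbf s}\|^2\le\sum_{\mathbf s}\omega\|\sqrt G\psi_{\mathbf s}\|^2$. Summing, and applying Cauchy-Schwarz again,
\begin{equation}\label{eq:CS}
\Pr[\mathcal A\cap\mathcal G]\le\mathbb V[\omega\mathbf1_{\mathcal A}\mathbf1_{\mathcal G}]
\le\mathbb V[2^J\mathbf1_{\mathcal G}]^{1/2}\;\mathbb V[2^{-J}\omega^2\mathbf1_{\mathcal A}]^{1/2}.
\end{equation}

\emph{The first factor.} Fix $h$ and the marks. Let $\Theta_{\mathbf o}$ be the effect operator, on the initial system of $D_p$, of obtaining the values $\mathbf o\in\{\pm1\}^J$ of $Z$ in the marked rounds. Sum out the rounds from last to first. An unmarked round contributes the identity, and a marked round contributes at most $1/2$ by Lemma~\ref{lem:rigid}. So $\Theta_{\mathbf o}\le2^{-J}$. The guess of $\mathbf o$ comes from a measurement $\{\Xi_{\mathbf o}\}$ on the other initial systems, and $\sum_{\mathbf o}\Theta_{\mathbf o}\otimes\Xi_{\mathbf o}\le2^{-J}$. Hence $\mathbb V[2^J\mathbf1_{\mathcal G}]\le1$.

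\emph{The second factor.} In a good round owned by $p$, put $w_i=\omega_i^2/2$ if it is marked, and $w_i=1/2$ if it is unmarked and lost. In all other cases put $w_i=1$. Then $2^{-J}\omega^2\le2^\ell\prod_{i\le\tau}w_i$.

Condition on the whole virtual history before a good round owned by $p$. The state is then a fixed unit vector, with some value of $\zeta$, and the questions are drawn from $P(\cdot|x_{<i})$. The round is unmarked and lost with probability at least $\pi\zeta/2$. Given a mark, $\omega_i=6$ has probability at most $\kappa\zeta$ by Lemma~\ref{lem:rigid}. The conditional expectation of $w_i$ is therefore at most
\[
1-\xi-\frac{\pi\zeta}4+\xi\Big(\frac{18}{25}+18\kappa\zeta\Big)=1-\frac{7\xi}{25}\le e^{-\xi/4}.
\]
If $n_p$ counts the rounds up to $\tau$ owned by $p$, iterating gives $\mathbb V[e^{\xi n_p/4}\prod_{i\le\tau}w_i]\le1$. On $\mathcal A$ we have $n_p\ge g/t$ and $\ell\le\eta N$. So \eqref{eq:CS} yields
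\[
\Pr[\mathcal A\cap\mathcal G]\le2^{\eta N/2}e^{-\xi g/(8t)}.
\]
For $\eta\le\eta_0=\xi\delta/(32t)$ this is $2^{-\Omega(n)}$, uniformly in $\eta$. Summing over $p$ proves the proposition.
\end{proof}

\subsection{Classical Attacks}\label{sec:attack}

Consider a distribution on a product of $t$ finite sets, and call the elements of these sets vertices. A \emph{star} is a product set $U=U_1\times\dots\times U_t$ of positive probability in which some factor is a single vertex.

\begin{lemma}\label{lem:star}
There are stars $U^1,U^2,\dots$, no two sharing a vertex, with $\sum_j\Pr[U^j]^{1/t}\ge1/(12t)$.
\end{lemma}
\begin{proof}
Let $d(v)$ be the marginal probability of vertex $v$, and let $d(U)$ be the sum of $d$ over all vertices of $U$. Take a maximal vertex-disjoint family of stars that satisfy $\Pr[U]^{1/t}\ge d(U)/(6t)$. It suffices to show that $\sum_jd(U^j)\ge1/2$.

If not, the tuples that avoid all used vertices have probability above $1/2$. Assign each of them to its vertex of largest $d$. Since $\sum_vd(v)=t$, some $v$ with $d=d(v)>0$ is assigned probability at least $d/(2t)$. In each other coordinate, greedily split the unused vertices of weight at most $d$ into at most $1/d+1\le2/d$ groups, each of weight at most $2d$. Some choice of groups forms with $v$ a star $U$ with $\Pr[U]\ge(d/2)^t/t\ge(d/3)^t$ and $d(U)\le2td$. This contradicts maximality.
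\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
Append dummy questions so that each device receives exactly $r$. A \emph{view} is the list of questions and answers of one device. For a tuple $\mathbf u$ of partial views, let $\mathsf P(\mathbf u)$ be the probability that the honest devices give these answers to these questions. Extending one view by a question and summing over its answer leaves $\mathsf P$ unchanged.

Let $\mathcal S_0$ be the set of pairs $(x,\mathbf v)$ such that $\mathbf v$ is the tuple of views of an accepting execution on $x$ and $\mathsf P(\mathbf v)>0$. Operations of different devices commute, so this execution has probability $\mathsf P(\mathbf v)$ given $x$. Completeness gives $\sum_{\mathcal S_0}\mathsf P(\mathbf v)\ge2^{n-1}$. Call a set of pairs \emph{consistent} if any two distinct views of the same device first differ in a question.

We claim the following. Suppose that all members of a nonempty $\mathcal S\subseteq\mathcal S_0$ extend $\mathbf u$, with $j$ questions remaining in total, and put $W=\sum_{\mathcal S}\mathsf P(\mathbf v)/\mathsf P(\mathbf u)$. Then $\mathcal S$ has a consistent subset of size at least $W^{1/t}(12t)^{-j}$.

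For $j=0$, the set $\mathcal S$ is consistent and $W=|\mathcal S|\ge1$. For $j>0$, weight the members by $\mathsf P(\mathbf v)$ and apply Lemma~\ref{lem:star} to the next questions of the unfinished devices. If there are fewer than $t$ of them, the bound only improves. We obtain subsets $\mathcal S_i$ with weights $W_i$ satisfying $\sum_iW_i^{1/t}\ge W^{1/t}/(12t)$.

In $\mathcal S_i$, some device has a fixed next question. For each answer $a$ of positive probability, let $\mathbf u_a$ be the extended tuple, and let $W_{i,a}$ be the weight, relative to $\mathbf u_a$, of the members of $\mathcal S_i$ that extend it. Then $W_i=\sum_aW_{i,a}\mathsf P(\mathbf u_a)/\mathsf P(\mathbf u)$ is a convex combination, so some $W_{i,a}\ge W_i$. Apply the induction hypothesis to that set. The union over $i$ is consistent, because members of different stars differ in the next question of every unfinished device. This proves the claim.

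The views in a consistent set are all produced by one choice of deterministic devices. Such devices have only one execution on each $x$, so they are accepted on at least $2^{(n-1)/t}(12t)^{-rt}$ distinct strings. At least half of these give the same first output bit. Take the source uniform on that part.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
The prefixes of the question sequences of each device form a rooted tree. A \emph{context} is a choice of one path from the root in each tree, and each $x$ determines a context $\mathcal C_x$. The honest devices give a distribution of answers on the nodes of each context, and these distributions agree on intersections. Call a family of contexts \emph{classical} if one joint distribution has all of them as marginals.

Any two contexts form a classical family. If two classical families both contain $\mathcal C'$ and share no node outside $\mathcal C'$, their union is classical. Both facts follow by sampling the two sides independently given their common part.

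We claim that for every context $\mathcal C$ and every set $\mathcal S$ of at least $2^{(3t+1)j}$ strings, there are $2^j$ strings in $\mathcal S$ whose contexts form a classical family together with $\mathcal C$. The case $j=0$ has been shown. For $j>0$, it suffices to find a context $\mathcal C'$ and disjoint $\mathcal S_1,\mathcal S_2\subseteq\mathcal S$, each of size at least $2^{(3t+1)(j-1)}$, such that any node used by two of $\mathcal S_1,\mathcal S_2,\mathcal C$ lies in $\mathcal C'$. We then apply induction to $(\mathcal C',\mathcal S_1)$ and $(\mathcal C',\mathcal S_2)$, and glue both families to $\{\mathcal C,\mathcal C'\}$.

Start with two halves of $\mathcal S$ and treat the trees in turn. A \emph{branch} off a path is a component of the tree with that path removed, and it holds the strings that enter it. Suppose some branch off $\mathcal C$ holds more than half of each $\mathcal S_i$. Then restrict both sets to that branch, and let $\mathcal C'$ lead to the deepest node visited by more than half of each restricted set. Otherwise let $\mathcal C'$ agree with $\mathcal C$ in this tree. In both cases the strings meet $\mathcal C$ only inside $\mathcal C'$, and no branch off $\mathcal C'$ holds more than half of both sets.

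Group the strings by their branch off $\mathcal C'$, with a separate group for each string that never leaves the path. Some union of groups holds at least a quarter of one $\mathcal S_i$ and at most half of the other. Indeed, take a single group if one holds a quarter of either set, and otherwise add groups until a quarter of either set is first reached. Keep the first set inside this union and the second outside it. They now share no node off $\mathcal C'$ in this tree. Each set has shrunk by a factor at most $8$ per tree, which proves the claim.

By completeness, at least $2^{n-2}$ strings are accepted with probability at least $1/4$. Apply the claim to them with $j=\lfloor(n-2)/(3t+1)\rfloor$. Classical devices with shared randomness then reproduce the honest behaviour on $2^j$ of these strings. Some fixing of the randomness is accepted on at least $2^{j-2}$ strings, and at least $2^{j-3}\ge2^{n/(3t+1)-5}$ of those give the same first output bit.
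\end{proof}

\end{document}
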